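\documentclass{amsart}

\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\asdimB}{\mathrm{asdim}_{\mathrm{B}}}

\begin{document}

\title[Solvable groups and hyperfinite equivalence relations]{Solvable groups of finite Hirsch length and \\ hyperfinite equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
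Weiss asked whether every Borel action of a countable amenable group has a hyperfinite orbit equivalence relation. We prove that this is so whenever each finitely generated subgroup of the acting group is virtually solvable of finite Hirsch length. The action need not be free. The theorem applies to the lamplighter groups $\Z_2\wr\Z^d$, to the solvable Baumslag--Solitar groups, and to all countable amenable linear groups in positive characteristic or over the algebraic numbers. It extends results of Schneider--Seward and of Conley--Jackson--Marks--Seward--Tucker-Drob. We also show that the Borel asymptotic dimension of an action of a virtually solvable group is at most the Hirsch length, with equality for free actions. The proof combines orthogonal marker constructions with a color reduction technique from distributed computing.
\end{abstract}
\maketitle


\section{Introduction} \label{SEC INTRO}

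In this paper we enlarge the class of countable groups for which every orbit equivalence relation is known to be hyperfinite. A Borel equivalence relation on a standard Borel space is called \emph{hyperfinite} when it is an increasing union of Borel equivalence relations with finite classes. For a Borel action of a countable group $G$ on a standard Borel space $X$, we write $E^X_G$ for the relation of lying in the same orbit.

Ornstein and Weiss \cite{OW} showed that if $G$ is amenable, then $E^X_G$ is hyperfinite off a null set for any given Borel probability measure on $X$. Weiss \cite{W} asked whether the null set can be dispensed with. A positive answer would characterize amenability, because every non-amenable countable group has a Borel action that is not hyperfinite \cite{JKL}.

The question was answered for $\Z$ by Weiss \cite{W} and Slaman--Steel \cite{SlSt}, for $\Z^n$ by Weiss in unpublished work, and for finitely generated groups of polynomial growth by Jackson, Kechris, and Louveau \cite{JKL}. Gao and Jackson \cite{GJ} then treated all countable abelian groups, and Schneider and Seward \cite{SS} all countable locally nilpotent groups.

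The first groups of exponential growth were reached by Conley, Jackson, Marks, Seward, and Tucker-Drob \cite{CJMST}, who introduced \emph{Borel asymptotic dimension} for the purpose. They answered Weiss's question for polycyclic groups and for locally virtually nilpotent groups. For a larger class, which contains the lamplighter group $\Z_2\wr\Z$ and the virtually solvable groups of finite Pr\"ufer rank, they proved that \emph{free} actions are hyperfinite. More recently Bernshteyn and Yu \cite{BY} proved hyperfiniteness for Borel graphs of polynomial growth, and Greb\'ik, Marks, Rozho\v{n}, and Shinko \cite{GMRS} for growth up to $\exp(O(r^\gamma))$ with $\gamma\approx 0.15$. As the latter authors point out, no finitely generated group of intermediate growth is known in this range, and the non-free actions of $\Z_2\wr\Z$ have remained an open case.

Our main result covers arbitrary actions of all solvable groups of finite Hirsch length. The \emph{Hirsch length} $h(G)$ of a solvable group is the sum of the torsion-free ranks of the factors of its derived series. It places no restriction on torsion.

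\begin{thm} \label{THM MAIN}
Let $G$ be a countable group all of whose finitely generated subgroups are virtually solvable of finite Hirsch length. Then $E^X_G$ is hyperfinite for every Borel action of $G$ on a standard Borel space $X$.
\end{thm}

This contains the theorem of \cite{SS}, and it settles Weiss's question for $\Z_2\wr\Z$, for the groups $BS(1,n)$, and for all countable locally polycyclic groups. It also applies to groups such as $\Z_2\wr\Z^2$ that lie outside the hypotheses of \cite{CJMST}, and for which, as far as we know, even the free case was open. The following consequence answers the question for two natural classes of linear groups.

\begin{cor} \label{COR LINEAR}
Let $K$ be a field that has positive characteristic or is algebraic over $\Q$, and let $G\leq \mathrm{GL}_n(K)$ be countable. Then $G$ is amenable if and only if all of its Borel actions are hyperfinite.
\end{cor}

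Behind Theorem \ref{THM MAIN} is an exact computation of dimension. It shows in particular that, among virtually solvable groups, our hypothesis is precisely the condition under which Borel asymptotic dimension is finite.

\begin{thm} \label{THM DIM}
Let $G$ be a countable virtually solvable group. Every Borel action of $G$ has Borel asymptotic dimension at most $h(G)$. Equality holds for every free Borel action on a non-empty space.
\end{thm}

There are two difficulties to overcome. The first concerns stabilizers. The groups in question may have uncountably many subgroups, and Schneider and Seward \cite[Section 8]{SS} showed that conjugacy of subgroups can be non-smooth even for nilpotent groups. We avoid stabilizers altogether by proving a statement about \emph{arbitrary} finite colorings, in which nearby points are allowed to have the same color. Such a statement makes sense for the group alone, and it can be carried through group extensions.

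The second difficulty arises in the extension step. Given a normal subgroup $N$, we cut the $N$-orbits into large pieces, color the pieces, and run a local construction for $G/N$ on the colors. The more colors there are, the farther this construction must look, and so the larger the pieces must be. But larger pieces have more neighbors and appear to need more colors. We break this circle by showing that the number of colors can be bounded independently of the size of the pieces. The tool is the color reduction of Cole and Vishkin \cite{CV}, applied along an infinite sequence of scales. The use of distributed algorithms in descriptive set theory was developed systematically by Bernshteyn \cite{B}.

All of our constructions preserve clopen sets. We therefore also extend the topological theorems of \cite{GJ} and \cite{SS}. Recall that $E_0$ is the relation of eventual equality on $2^\N$.

\begin{thm} \label{THM CONT}
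Let $G$ be as in Theorem \ref{THM MAIN}. For every free continuous action of $G$ on a zero-dimensional Polish space $X$, there is a continuous embedding of $E^X_G$ into $E_0$.
\end{thm}

We actually prove Theorems \ref{THM MAIN} and \ref{THM CONT}, and the upper bound in Theorem \ref{THM DIM}, for a wider class of groups. It includes $\Gamma\wr\Z^d$ for every finite group $\Gamma$, the Houghton groups, and every group treated in \cite{CJMST}. We do not settle Weiss's question for all solvable groups. In particular $\Z\wr\Z$, which has infinite Hirsch length and is named in \cite{GMRS} as the next test case, remains open.

The paper is arranged as follows. Section \ref{SEC PRELIM} fixes terminology and introduces the class of groups we work with. In Section \ref{SEC MARKER} we define the \emph{width} of a group and bound it for abelian groups using marker sets. Section \ref{SEC ORTHO} contains two lemmas that place the boundaries of colorings in general position. The color reduction is carried out in Section \ref{SEC COLOR}, and it is used in Section \ref{SEC EXT} to control the width of extensions. Section \ref{SEC UNION} deals with increasing unions, and the theorems above are proved in Section \ref{SEC FINAL}.


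\section{Preliminaries} \label{SEC PRELIM}

All groups are countable and act on the left. For subsets $\Omega,T$ of a group we write
$$\Omega^T=\{tat^{-1} : t\in T,\ a\in\Omega\},$$
while $T^i$ with $i\in\N$ denotes the set of $i$-fold products. Logarithms are to base $2$, and $\exp_k$ is the $k$-fold iterate of $n\mapsto 2^n$. When we choose the ``first'' element of a finite set with some property, we refer to a linear order fixed in advance.

\subsection{Equivalence relations and Borel asymptotic dimension}

We use the definition of \cite{CJMST}, written in terms of the group. A Borel action $G\acts X$ has \emph{Borel asymptotic dimension} at most $d$ if for every finite $S\subseteq G$ there are a finite $R\subseteq G$ and a Borel equivalence relation $F$ on $X$ such that, for every $x$, we have $[x]_F\subseteq Rx$ and the set $Sx$ meets at most $d+1$ classes of $F$. The least such $d$, or $\infty$ if there is none, is denoted $\asdimB(G\acts X)$.

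An \emph{embedding} of an equivalence relation $E$ into an equivalence relation $E'$ is an injection $f$ such that $x\mathrel{E}y \Leftrightarrow f(x)\mathrel{E'}f(y)$. Given a continuous action $G\acts X$, an equivalence relation $F$ on $X$ is \emph{$G$-clopen} if $\{x : x\mathrel{F}gx\}$ is clopen for each $g\in G$. We quote two results. References to numbered statements in \cite{SS} follow the arXiv version of 2013.

\begin{lem}[{\cite[Proposition 4.6]{KST}, \cite[Corollary 3.2]{SS}}] \label{LEM PROPER}
Let $G\acts X$ be a Borel action on a standard Borel space and let $D\subseteq G$ be finite. There is a Borel function $c$ from $X$ to a finite set such that $c(gx)\neq c(x)$ whenever $g\in D$ and $gx\neq x$. If the action is a free continuous action on a zero-dimensional Polish space, then $c$ can be taken to be continuous.
\end{lem}

\begin{lem}[{Gao--Jackson \cite{GJ}; see \cite[Lemma 3.7]{SS}}] \label{LEM E0}
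Suppose that $G$ acts freely and continuously on a zero-dimensional Polish space $X$. For $n\geq 1$ let $F_n$ be a $G$-clopen equivalence relation and $K_n\subseteq G$ a finite set with $[x]_{F_n}\subseteq K_nx$ for all $x$. Then the relation $\bigcup_k\bigcap_{n\geq k}F_n$ embeds continuously into $E_0$.
\end{lem}

\subsection{Solvable groups and Hirsch length}

By the \emph{rank} of an abelian group $A$ we mean $\dim_\Q(A\otimes\Q)$. Thus every abelian torsion group has rank $0$. The Hirsch length of a virtually solvable group is that of any solvable subgroup of finite index. Besides abelian factors, our method allows locally finite factors whose finite subgroups do not grow extremely fast.

\begin{defn} \label{DEFN ADM}
A locally finite normal subgroup $N$ of $G$ is \emph{tame in $G$} if for all finite $\Omega\subseteq N$ and $T\subseteq G$ there is $k$ such that $|\langle\Omega^{T^i}\rangle|\leq\exp_k(i)$ for all large $i$. The group $G$ is \emph{admissible} if it has a series
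$$G=G_0\geq G_1\geq\cdots\geq G_s=\{1\}$$
of normal subgroups in which each factor $G_i/G_{i+1}$ is either abelian of finite rank or tame in $G/G_{i+1}$.
\end{defn}

The sum of the ranks of the abelian factors in such a series is the Hirsch length $h(G)$ of the elementary amenable group $G$, and it does not depend on the series \cite[Section 1.5]{H}.

A union of finite normal subgroups is clearly tame. So is the base group of a restricted wreath product $\Gamma\wr Q$ with $\Gamma$ finite, since the elements of $\Omega^{T^i}$ are all supported in one set of size $O(|T|^i)$. For the same reason, the group of finitary permutations of a set is tame in any countable permutation group containing it. Hence $\Gamma\wr Q$ is admissible whenever $Q$ is, and so are the Houghton groups, which are extensions of a finitary symmetric group by $\Z^d$.

\begin{lem} \label{LEM ADM}
\begin{enumerate}
\item[\rm (i)] Virtually solvable groups of finite Hirsch length are admissible.
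\item[\rm (ii)] If $G$ is admissible and $H\leq G$, then $H$ is admissible and $h(H)\leq h(G)$.
\item[\rm (iii)] If $G$ is admissible, finitely generated, and infinite, then some normal subgroup of finite index maps onto $\Z$ with a kernel of Hirsch length $h(G)-1$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), use the derived series of a solvable normal subgroup of finite index. For (ii), intersect the series with $H$. For (iii), let $i$ be least with $G/G_{i+1}$ infinite. Then $G_i$ has finite index, so $G_i/G_{i+1}$ is finitely generated and infinite. It is therefore not locally finite. So it is abelian, and it maps onto $\Z$ with a kernel whose rank is smaller by one.
\end{proof}


\section{Marker sets and perturbations of colorings} \label{SEC MARKER}

It is convenient to treat the Borel and the continuous settings together. By a \emph{$G$-space} we mean a set $X$ with an action of $G$ and a $G$-invariant algebra $\cB$ of subsets of $X$. The examples to keep in mind are the Borel sets of a Borel action and the clopen sets of a continuous action. A $G$-space is also an $H$-space for every $H\leq G$.

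A \emph{coloring} of $X$ is a function into a finite set whose fibers belong to $\cB$. No properness is assumed. Any function of $x$ that is determined by finitely many values $c(gx)$, with the colorings $c$ and the elements $g$ fixed, is again a coloring. We use this without comment.

For finite $R\subseteq G$, a coloring $c'$ is an \emph{$R$-perturbation} of $c$ if $c'(x)\in c(Rx)$ for every $x$. An $R'$-perturbation of an $R$-perturbation of $c$ is an $RR'$-perturbation of $c$. Notice also that
\begin{equation} \label{EQ PERSIST}
\text{if $c$ is constant on $RDx$, then every $R$-perturbation of $c$ is constant on $Dx$.}
\end{equation}

\begin{defn} \label{DEFN WIDTH}
The \emph{width} $w(G)$ is the least $m\geq 1$ with the following property, or $\infty$ if there is none. For every finite $S\subseteq G$ there is a finite $R\subseteq G$ such that every coloring of every $G$-space has $R$-perturbations $c_1,\ldots,c_m$ with the property that, for each $x$, at least one $c_i$ is constant on $Sx$.
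\end{defn}

One should think of $w(G)-1$ as a dimension. It is essential that $R$ depends only on $S$, and not on the space or on the number of colors. Clearly $w(G)\leq m$ if every finitely generated subgroup of $G$ has width at most $m$. As in classical dimension theory, there is an equivalent definition in terms of multiplicity.

\begin{lem} \label{LEM MULT}
We have $w(G)\leq m$ if and only if for every finite $S\subseteq G$ there is a finite $R\subseteq G$ such that every coloring of every $G$-space has an $R$-perturbation taking at most $m$ values on each set $Sx$.
\end{lem}

\begin{proof}
We may assume that $S$ is symmetric and contains $1$. Given $c_1,\ldots,c_m$ as in Definition \ref{DEFN WIDTH}, let $i(x)$ be the least $i$ such that $c_i$ is constant on $Sx$, and put $c'(x)=c_{i(x)}(x)$. If $y\in Sx$ then $x\in Sy$, and hence
\begin{equation} \label{EQ INDEX}
c'(y)=c_{i(y)}(x).
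\end{equation}
So $c'$ takes at most $m$ values on $Sx$.

Conversely, let $c'$ be an $R$-perturbation of $c$ taking at most $m$ values on each set $S^{2m}x$. For $1\leq i\leq m$ let $c_i(x)$ be the first color in $c'(S^{2i-1}x)$. These are $RS^{2m}$-perturbations of $c$. For each $x$, the $m+1$ non-empty sets $c'(S^{2i}x)$, $0\leq i\leq m$, are increasing and have at most $m$ elements. So $c'(S^{2i-2}x)=c'(S^{2i}x)$ for some $i$. Since $S^{2i-2}\subseteq S^{2i-1}s\subseteq S^{2i}$ for $s\in S$, this $c_i$ is constant on $Sx$.
\end{proof}

The usual marker lemma produces a maximal separated set. Without a proper coloring we cannot separate points of equal color, but nothing else is lost.

\begin{lem} \label{LEM MARKER}
Let $c$ be a coloring of a $G$-space $X$ and let $1\in F\subseteq G$ be finite and symmetric. There is $Y\in\cB$ such that $FY=X$, and such that $c(y)=c(y')$ whenever $y,y'\in Y$ and $y'\in Fy$.
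\end{lem}

\begin{proof}
Number the colors $1,\ldots,n$. Put $Y_j=c^{-1}(j)\setminus F(Y_1\cup\cdots\cup Y_{j-1})$ and $Y=\bigcup_jY_j$.
\end{proof}

The next corollary is a form of the packing argument of \cite{JKL}.

\begin{cor} \label{COR DOUBLE}
Let $1\in B\subseteq G$ be finite and symmetric, and suppose that $B^4$ is covered by $m$ sets of the form $Bg$. Then every coloring of a $G$-space has a $B^2$-perturbation taking at most $m$ values on each set $B^2x$.
\end{cor}

\begin{proof}
Apply Lemma \ref{LEM MARKER} with $F=B^2$, and let $c'(x)$ be the first color in $c(Y\cap B^2x)$. The values of $c'$ on $B^2x$ lie in $c(Y\cap B^4x)$. Any two points of a set $Bgx$ differ by an element of $B^2$, so $c$ is constant on $Y\cap Bgx$.
\end{proof}

For a finite set $\Omega$ of commuting elements and an integer $r\geq 1$, let
$$\Bx(\Omega,r)=\Big\{\prod_{a\in\Omega}a^{n_a} : |n_a|\leq r\Big\}.$$

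\begin{lem} \label{LEM ABELIAN}
\begin{enumerate}
\item[\rm (i)] If $E=\Bx(\Omega,2r)\subseteq G$, then every coloring of a $G$-space has an $E$-perturbation taking at most $4^{|\Omega|}$ values on each set $Ex$.
\item[\rm (ii)] An abelian group of rank $d$ has width at most $4^d$. A locally finite group has width $1$.
\end{enumerate}
\end{lem}

\begin{proof}
The integers in $[-4r,4r]$ are covered by four translates of those in $[-r,r]$. So (i) follows from Corollary \ref{COR DOUBLE} with $B=\Bx(\Omega,r)$. For (ii) use Lemma \ref{LEM MULT} and the same corollary. In the abelian case a given finite set lies in a subgroup $\Z^e\times\Gamma$ with $e\leq d$ and $\Gamma$ finite, and we take $B=[-r,r]^e\times\Gamma$ with $r$ large. In the locally finite case we take $B$ to be a finite subgroup.
\end{proof}


\section{Orthogonal perturbations} \label{SEC ORTHO}

Gao and Jackson \cite{GJ} call two partitions orthogonal when their parallel boundaries are far apart, so that no point is near the boundaries of many pairwise orthogonal partitions. Our first lemma achieves the same effect in any group of finite width. The case $P=\{1\}$ is an analogue of Ostrand's theorem \cite{O} in dimension theory. The important feature is that the bound does not deteriorate when we look at many $N$-orbits at once.

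\begin{lem} \label{LEM ORTHO}
Let $N\lhd G$ have finite width $m$. Let $M\geq 1$, and let $P\subseteq G$ and $F\subseteq N$ be finite. There is a finite $R\subseteq N$ such that any colorings $c_1,\ldots,c_M$ of a $G$-space have $R$-perturbations $c_1',\ldots,c_M'$ with the following property. For each $x$, all but at most $m-1$ of the $c_j'$ are constant on each of the sets $Fpx$, $p\in P$.
\end{lem}

\begin{proof}
Call a pair $(J,\pi)$ a \emph{task} if $J\subseteq\{1,\ldots,M\}$ has exactly $m$ elements and $\pi:J\to P$. For finite $E\subseteq N$, say that colorings $c_1,\ldots,c_M$ \emph{fulfill} this task \emph{at scale $E$} if for every $x$ there is $j\in J$ such that $c_j$ is constant on $E\pi(j)x$. The conclusion of the lemma says exactly that $c_1',\ldots,c_M'$ fulfill every task at scale $F$.

First consider one task $(J,\pi)$ and one scale $E$. Let $E'=\bigcup_{p\in P}p^{-1}Ep\subseteq N$, and let $R'\subseteq N$ be given by Definition \ref{DEFN WIDTH} for $E'$. The coloring
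$$v(x)=\big(c_j(\pi(j)x)\big)_{j\in J}$$
has $R'$-perturbations $v_j$, which we index by $j\in J$, such that for each $x$ one of them is constant on $E'x$. For $j\in J$ let $c_j'(y)$ be the $j$-th coordinate of $v_j(\pi(j)^{-1}y)$, and for $j\notin J$ let $c_j'=c_j$. If $v_j$ is constant on $E'x$, then $c_j'$ is constant on $\pi(j)E'x\supseteq E\pi(j)x$. So the task is fulfilled at scale $E$. Moreover each $c_j'$ is an $R(E)$-perturbation of $c_j$, where $R(E)=\{1\}\cup(R')^P$ is a finite subset of $N$.

Now list the tasks as $\tau_1,\ldots,\tau_n$. Put $E_n=F$ and $E_{k-1}=R(E_k)E_k$. For $k=1,\ldots,n$ in turn, replace the current colorings by $R(E_k)$-perturbations that fulfill $\tau_k$ at scale $E_k$. By \eqref{EQ PERSIST}, a task that is fulfilled at scale $E_{k-1}$ before step $k$ is fulfilled at scale $E_k$ after it. So at the end every task is fulfilled at scale $F$, and we may take $R=R(E_1)\cdots R(E_n)$.
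\end{proof}

The second lemma concerns only the group $\Z$. It is needed for the sharp bound in Theorem \ref{THM DIM} but not for hyperfiniteness. Its point is that each coloring is built using only some of the available data. For a finite set $\Sigma$ we regard $(\Sigma^\Z)^a$ as a $\Z$-space with the clopen algebra and the action $(k\cdot y)_i(p)=y_i(p+k)$.

\begin{lem} \label{LEM LINE}
Let $a,M,\ell$ be positive integers, and let $\cA$ be the set of pairs $(j,J)$ with $1\leq j\leq M$ and $\varnothing\neq J\subseteq\{1,\ldots,a\}$. There is $r$ such that for every finite set $\Sigma$ there are colorings $\rho_\alpha:(\Sigma^\Z)^a\to\Sigma$, $\alpha\in\cA$, satisfying the following for all $\alpha=(j,J)$ and all $y=(y_1,\ldots,y_a)$:
\begin{enumerate}
\item[\rm (i)] $\rho_\alpha(y)$ depends only on $(y_i)_{i\in J}$, and it equals $y_{\min J}(p)$ for some $|p|\leq r$;
\item[\rm (ii)] if $\alpha'=(j',J')\neq\alpha$ and $J'\subseteq J$, then at least one of $\rho_\alpha$, $\rho_{\alpha'}$ is constant on $\{k\cdot y : |k|\leq\ell\}$.
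\end{enumerate}
\end{lem}

\begin{proof}
Put $u=4|\cA|(4\ell+1)$ and $r=3u$. A \emph{break} of a sequence $z$ is an integer $k$ with $z(k)\neq z(k+1)$. All the constructions below commute with the shift and have finite range.

Apply Lemma \ref{LEM MARKER} to the $\Z$-space $\Sigma^\Z$, to the coloring by the $0$-th coordinate, and to $F=[-u,u]$. This assigns to each sequence $y_i$ a set of markers in $\Z$. Every integer is within $u$ of a marker, and $y_i$ agrees at any two markers within $u$ of each other. Let $z_i(p)$ be the value of $y_i$ at the last marker $\leq p$, which lies in $[p-2u,p]$. If $k$ is a break of $z_i$, then $k+1$ is a marker and the preceding marker is more than $u$ away. So distinct breaks of $z_i$ are more than $u$ apart.

List $\cA$ so that $|J|$ is non-decreasing. We define sequences $z_\alpha$ in this order, each having its breaks more than $u/2$ apart. Let $\alpha=(j,J)$ and $z=z_{\min J}$. For each break $k$ of $z$, let $\delta_k\in[0,u/2]$ be the least integer such that $k+\delta_k$ is more than $2\ell$ away from all breaks of $z_{\alpha'}$, for all earlier $\alpha'=(j',J')$ with $J'\subseteq J$. Such an integer exists. Indeed, the relevant breaks lie in an interval of length $u/2+4\ell\leq u$, so each $z_{\alpha'}$ has at most two of them and rules out at most $2(4\ell+1)$ values of $\delta_k$.

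Set $z_\alpha(p)=z(k)$ if $k<p\leq k+\delta_k$ for a break $k$ of $z$, and $z_\alpha(p)=z(p)$ otherwise. The breaks of $z_\alpha$ are the integers $k+\delta_k$, and these are more than $u/2$ apart. Finally put $\rho_\alpha(y)=z_\alpha(0)$. Clause (i) is clear. In clause (ii), the later of the two sequences was made to avoid the breaks of the earlier one, so they cannot both have a break in $[-\ell,\ell]$.
\end{proof}


\section{Color reduction along normal subgroups} \label{SEC COLOR}

We now come to the main technical step. We would like to replace a coloring by a short code which records when nearby points have the same color.

\begin{defn} \label{DEFN BETA}
Let $D\subseteq G$ be finite. A coloring $\kappa$ \emph{$D$-determines} a coloring $c$ if
$$y\in Dx \ \text{ and } \ \kappa(y)=\kappa(x) \quad\Longrightarrow\quad c(y)=c(x).$$
Let $\beta(D)$ be the least $n\geq 1$ for which there is a finite $R\subseteq G$ such that every coloring of every $G$-space has an $R$-perturbation that is $D$-determined by a coloring with values in $\{0,1\}^n$. A normal subgroup $N\lhd G$ is \emph{codable} if
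$$\sup\{\beta(ET) : E\subseteq N \text{ finite}\}<\infty \quad\text{for every finite } T\subseteq G.$$
\end{defn}

The relation ``$D$-determines'' is transitive, and $\beta$ is monotone in $D$. The following is immediate from the definitions:
\begin{equation} \label{EQ PULL}
\begin{array}{c}
\text{if $\kappa$ $(RDR^{-1})$-determines $c$, and $(\kappa',c')$ is an $R$-perturbation of the pair $(\kappa,c)$,}\\
\text{then $\kappa'$ $D$-determines $c'$.}
\end{array}
\end{equation}
By \eqref{EQ INDEX}, the coloring $i(\cdot)$ in the proof of Lemma \ref{LEM MULT} $S$-determines $c'$. So $\beta(D)\leq w(G)$ for every $D$, and therefore
\begin{equation} \label{EQ CODABLE}
\text{if $w(G)<\infty$, then every normal subgroup of $G$ is codable.}
\end{equation}
Our aim is to prove that tame subgroups and abelian normal subgroups of finite rank are codable, without knowing anything about $w(G)$. We start from the Cole--Vishkin reduction \cite{CV}.

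\begin{lem} \label{LEM CV}
Suppose that the coloring $\kappa:X\to\{0,1\}^n$ takes at most $m$ values on each set $Dx$. Then $\kappa$ is $D$-determined by a coloring with values in $\{0,1\}^{n'}$ for some $n'\leq m(\log n+2)$. Consequently $\beta(D)\leq 16|D|^2$ for every non-empty finite $D$.
\end{lem}

\begin{proof}
For each $x$, choose the first list of $m$ coordinates, repetitions allowed, such that every element of $\kappa(Dx)\setminus\{\kappa(x)\}$ differs from $\kappa(x)$ in one of them. Let $\kappa'(x)$ consist of this list together with the values of $\kappa(x)$ in the listed coordinates. This takes $m\lceil\log 2n\rceil$ bits. If $y\in Dx$ and $\kappa'(y)=\kappa'(x)$, then $\kappa(y)$ agrees with $\kappa(x)$ in all the listed coordinates, and so $\kappa(y)=\kappa(x)$.

For the last claim take $m=|D|$. If $n\geq 16m^2$, then $m(\log n+2)\leq\frac14\sqrt{n}(\log n+2)<n$. So we can start from any coloring and repeat the reduction until fewer than $16m^2$ bits remain.
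\end{proof}

The bound $16|D|^2$ depends on the size of $D$ only because a coloring may take $|D|$ values on $Dx$. Perturbing first lowers the number of values, at the price of passing to a larger scale.

\begin{lem} \label{LEM STEP}
Let $E,R,T\subseteq G$ be finite and non-empty. Suppose that every coloring of every $G$-space has an $R$-perturbation taking at most $m$ values on each set $Ex$. Then
$$\beta(ET)\leq m|T|\big(\log\beta(E'T)+2\big),\quad\text{where } E'=RE(R^{-1})^T.$$
\end{lem}

\begin{proof}
Let $n=\beta(E'T)$, with witness $R_0$. A given coloring $c$ has an $R_0$-perturbation $c'$ that is $E'T$-determined by some $\kappa:X\to\{0,1\}^n$. Let $(\kappa_1,c_1)$ be an $R$-perturbation of $(\kappa,c')$ taking at most $m$ values on each set $Ex$. Since $RETR^{-1}\subseteq E'T$, it follows from \eqref{EQ PULL} that $\kappa_1$ $ET$-determines the $R_0R$-perturbation $c_1$ of $c$. Also $\kappa_1$ takes at most $m|T|$ values on each set $ETx$. Now apply Lemma \ref{LEM CV} to $\kappa_1$.
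\end{proof}

Each use of Lemma \ref{LEM STEP} gains a logarithm. If we can use it infinitely often, then the size of the initial scale is forgotten completely.

\begin{lem} \label{LEM DESCENT}
Let $(m_i)_{i\geq 0}$ and $(n_i)_{i\geq 0}$ be sequences of positive integers such that, for all $i$,
$$m_i\geq 16,\qquad m_{i+1}\leq 2^{m_i},\qquad n_i\leq m_i(\log n_{i+1}+2).$$
Suppose that there is $k$ with $n_i\leq\exp_k(i)$ for all large $i$. Then $n_0\leq m_0^3$.
\end{lem}

\begin{proof}
Suppose that $n_i>m_i^3$. Then
$$\log n_{i+1}\geq n_i/m_i-2>n_i^{2/3}-2\geq\max\big(3m_i,\sqrt{n_i}\big).$$
So $n_{i+1}>2^{3m_i}\geq m_{i+1}^3$ and $n_{i+1}\geq 2^{\sqrt{n_i}}$. Thus if $n_0>m_0^3$, the numbers $u_i=\frac14\sqrt{n_i}$ satisfy $u_0\geq 16$ and $u_{i+1}\geq 2^{u_i}$ for all $i$. This gives $n_i\geq\exp_i(16)$, which exceeds $\exp_k(i)$ for large $i$.
\end{proof}

We apply this twice. The first application shows that, inside a fixed finitely generated subgroup of an abelian normal subgroup, the size of $E$ does not matter. This is what allows us to make no assumption on the orders of torsion elements.

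\begin{lem} \label{LEM SCALE}
Let $A\lhd G$ be abelian. Let $\Omega\subseteq A$ have size $k\geq 1$, and let $1\in T\subseteq G$ have finite size $\tau\geq 2$. Then $\beta(ET)\leq 2^{9k\tau}$ for every finite $E\subseteq\langle\Omega\rangle$.
\end{lem}

\begin{proof}
Choose $r$ with $E\subseteq\Bx(\Omega,2r)$. Put
$$\Omega_i=\Omega^{T^i},\qquad E_i=\Bx(\Omega_i,2\cdot 3^ir),\qquad n_i=\beta(E_iT),\qquad m_i=8^{k\tau^{i+1}}.$$
The sets $\Omega_i$ are increasing, $|\Omega_i|\leq k\tau^i$, and $E_iE_i(E_i^{-1})^T\subseteq E_{i+1}$. By Lemmas \ref{LEM ABELIAN}(i) and \ref{LEM STEP},
$$n_i\leq 4^{k\tau^i}\tau(\log n_{i+1}+2)\leq m_i(\log n_{i+1}+2).$$
We have $m_i\geq 64$ and $\tau\leq\log m_i$, so $m_{i+1}=m_i^\tau\leq 2^{(\log m_i)^2}\leq 2^{m_i}$. Finally, Lemma \ref{LEM CV} gives
$$n_i\leq 16\tau^2(4\cdot 3^ir+1)^{2k\tau^i},$$
which is at most $\exp_3(i)$ for large $i$. By Lemma \ref{LEM DESCENT}, $\beta(ET)\leq n_0\leq m_0^3=2^{9k\tau}$.
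\end{proof}

The second application removes the dependence on the finitely generated subgroup.

\begin{prop} \label{PROP CODE}
If $N\lhd G$ is abelian of finite rank, or is tame in $G$, then $N$ is codable.
\end{prop}

\begin{proof}
We may assume that $G$ is non-trivial, and consider only sets $T$ with $1\in T$ and $\tau=|T|\geq 2$. By Lemma \ref{LEM ABELIAN}(ii) there is $m$ such that every subgroup of $N$ has width at most $m$. Fix a non-empty finite $\Omega\subseteq N$, and put
$$H_i=\langle\Omega^{T^i}\rangle,\qquad n_i=\sup\{\beta(ET) : E\subseteq H_i\text{ finite}\}.$$
In the abelian case $n_i\leq 2^{9|\Omega|\tau^{i+1}}$ by Lemma \ref{LEM SCALE}. In the tame case $n_i\leq 16\tau^2|H_i|^2$ by Lemma \ref{LEM CV}. In both cases every $n_i$ is finite, and there is $k$ with $n_i\leq\exp_k(i)$ for large $i$.

Given a non-empty finite $E\subseteq H_i$, Lemma \ref{LEM MULT} applied to $H_i$ provides a finite $R\subseteq H_i$ satisfying the hypothesis of Lemma \ref{LEM STEP}. Since $RE(R^{-1})^T\subseteq H_{i+1}$, we obtain $n_i\leq m\tau(\log n_{i+1}+2)$. Lemma \ref{LEM DESCENT}, with $m_i=16m\tau$ for all $i$, now gives
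$$\beta(\Omega T)\leq n_0\leq(16m\tau)^3.$$
The right side does not depend on $\Omega$.
\end{proof}


\section{Group extensions} \label{SEC EXT}

Let $N\lhd G$. A coloring that is locally constant in the $N$-directions near $x$ looks, from $x$, like a coloring of $G/N$. The next lemma provides enough such colorings. Notice that the number $n$ of bits is fixed \emph{before} we say how large a region is to be examined.

\begin{lem} \label{LEM CHART}
Let $N\lhd G$ be codable and of finite width $a$. For every finite $T\subseteq G$ there is $n$ such that for all finite $P\subseteq G$ and $F\subseteq N$ there is a finite $R\subseteq G$ with the following property. For every coloring $c$ of a $G$-space $X$ there are $R$-perturbations $c_1,\ldots,c_a$ of $c$ and colorings $\kappa_1,\ldots,\kappa_a:X\to\{0,1\}^n$ such that
\begin{enumerate}
\item[\rm (i)] $\kappa_i$ $T$-determines $c_i$ for every $i$;
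\item[\rm (ii)] for every $x$ there is $i$ such that $\kappa_i$ is constant on each of the sets $Fpx$, $p\in P$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n$ be the supremum of $\beta(ET)$ over finite $E\subseteq N$. Given $P$ and $F$, let $R_1\subseteq N$ be as in Lemma \ref{LEM ORTHO} with $M=a$. Put $E=R_1(R_1^{-1})^T\subseteq N$, so that $R_1TR_1^{-1}\subseteq ET$, and let $R_0$ witness that $\beta(ET)\leq n$. Then $c$ has an $R_0$-perturbation $c'$ that is $ET$-determined by some $\kappa:X\to\{0,1\}^n$. Apply Lemma \ref{LEM ORTHO} to $a$ copies of the pair $(\kappa,c')$, obtaining $R_1$-perturbations $(\kappa_i,c_i)$. These satisfy (ii), and (i) follows from \eqref{EQ PULL}. Take $R=R_0R_1$.
\end{proof}

\begin{prop} \label{PROP EXT}
If $N\lhd G$ is codable, then $w(G)\leq w(N)\,w(G/N)$.
\end{prop}

\begin{proof}
Write $Q=G/N$, and assume that $a=w(N)$ and $b=w(Q)$ are finite. Let $g\mapsto\bar g$ be the quotient map and $q\mapsto\tilde q$ a section of it. Fix a finite set $1\in S\subseteq G$. We make the following choices, none of which depends on a $G$-space or a coloring.

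Let $K\subseteq Q$ be given by Definition \ref{DEFN WIDTH} for $\bar S$. Put $T=\tilde KS\tilde K^{-1}$, and let $n$ be given by Lemma \ref{LEM CHART} for $T$. Consider the $Q$-space $Y=(\{0,1\}^n)^Q$, with the clopen algebra and the action $(q\cdot y)(p)=y(pq)$. Its coloring $y\mapsto y(1)$ has $K$-perturbations $\rho_1,\ldots,\rho_b$ such that for each $y$ one of them is constant on $\bar S\cdot y$. Thus $\rho_j(y)\in y(K)$. By compactness, all the $\rho_j$ depend only on the coordinates in some finite set $L\subseteq Q$. Put
$$P=\{\widetilde{p\bar s} : p\in L,\ s\in S\},\qquad F=\{1\}\cup\{\tilde p\,s\,(\widetilde{p\bar s})^{-1} : p\in L,\ s\in S\}\subseteq N,$$
and let $R$ be given by Lemma \ref{LEM CHART} for $P$ and $F$.

Now let $c$ be a coloring of a $G$-space $X$, and take $c_i$ and $\kappa_i$ from Lemma \ref{LEM CHART}. Define $y_i:X\to Y$ by $y_i(x)(q)=\kappa_i(\tilde qx)$. For $1\leq i\leq a$ and $1\leq j\leq b$, put $z_{ij}(x)=\tilde qx$, where $q$ is the first element of $K$ with $\kappa_i(\tilde qx)=\rho_j(y_i(x))$. Then
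$$c_{ij}(x)=c_i(z_{ij}(x))$$
is a coloring, and it is an $R\tilde K$-perturbation of $c$. We claim that for each $x$ one of these $ab$ colorings is constant on $Sx$.

Choose $i$ as in Lemma \ref{LEM CHART}(ii), and then choose $j$ so that $\rho_j$ is constant on $\bar S\cdot y_i(x)$. Fix $s\in S$. For $p\in L$, the choice of $P$ and $F$ gives
$$y_i(sx)(p)=\kappa_i(\tilde psx)=\kappa_i(\widetilde{p\bar s}\,x)=(\bar s\cdot y_i(x))(p).$$
Hence $\rho_j(y_i(sx))=\rho_j(\bar s\cdot y_i(x))=\rho_j(y_i(x))$. This says that $\kappa_i$ agrees at the points $z_{ij}(sx)$ and $z_{ij}(x)$. Since $z_{ij}(sx)\in Tz_{ij}(x)$ and $\kappa_i$ $T$-determines $c_i$, we conclude that $c_{ij}(sx)=c_{ij}(x)$.
\end{proof}

The bound above is a product because the constructions run on the different $\kappa_i$ are unrelated, and may all fail at the same place. When the quotient is $\Z$, Lemma \ref{LEM LINE} lets us coordinate them.

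\begin{prop} \label{PROP EXTZ}
If $N\lhd G$ is codable and $G/N\cong\Z$, then $w(G)\leq w(N)+1$.
\end{prop}

\begin{proof}
Assume that $a=w(N)$ is finite, and put $M=a+1$. Let $\varphi:G\to\Z$ be a surjection with kernel $N$, and choose $t$ with $\varphi(t)=1$. Fix a finite symmetric set $1\in S\subseteq G$, and choose $\ell\geq 1$ with $\varphi(S)\subseteq[-\ell,\ell]$. Let $r$ be given by Lemma \ref{LEM LINE}. Put
$$T=\{t^pst^{-p'} : s\in S,\ |p|,|p'|\leq r\},$$
and let $n$ be given by Lemma \ref{LEM CHART} for $T$. Let $\rho_\alpha$ be the colorings from Lemma \ref{LEM LINE} for $\Sigma=\{0,1\}^n$. They depend only on the coordinates in some interval $[-L,L]$. Put
\begin{align*}
P&=\{t^{p+\varphi(s)}g : |p|\leq L,\ s\in S,\ g\in S^{2M}\},\\
F&=\{t^pst^{-p-\varphi(s)} : |p|\leq L,\ s\in S\}\subseteq N,
\end{align*}
and let $R$ be given by Lemma \ref{LEM CHART}. Note that $1\in F$.

Let $c$ be a coloring of a $G$-space $X$, and take $c_i$ and $\kappa_i$ from Lemma \ref{LEM CHART}. Define $y:X\to(\Sigma^\Z)^a$ by $y(x)_i(p)=\kappa_i(t^px)$. Say that $i$ is \emph{flat} at $x$ if
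$$\kappa_i(t^psx)=\kappa_i(t^{p+\varphi(s)}x)\quad\text{for all } |p|\leq L \text{ and } s\in S.$$
If every $i\in J$ is flat at $x$, then Lemma \ref{LEM LINE}(i) gives
\begin{equation} \label{EQ FLAT}
\rho_{(j,J)}(y(sx))=\rho_{(j,J)}(\varphi(s)\cdot y(x))\quad\text{for all } s\in S \text{ and all } j.
\end{equation}
Let $I_k(x)$ be the set of indices that are flat at every point of $S^kx$. By Lemma \ref{LEM CHART}(ii) and the choice of $P$ and $F$, the set $I_{2M}(x)$ is never empty. Also
\begin{equation} \label{EQ NEST}
I_{k+1}(x)\subseteq I_k(sx)\subseteq I_{k-1}(x)\quad\text{for } s\in S \text{ and } k\geq 1.
\end{equation}

For $1\leq j\leq M$ we define a coloring $c_j^*$ as follows. Given $x$, put $J=I_{2j-1}(x)$ and $i=\min J$. Let $p\in[-r,r]$ be least with $\kappa_i(t^px)=\rho_{(j,J)}(y(x))$, and set $c_j^*(x)=c_i(t^px)$. Each $c_j^*$ is an $R\{t^p : |p|\leq r\}$-perturbation of $c$.

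Fix $x$. The chain $I_0(x)\supseteq I_2(x)\supseteq\cdots\supseteq I_{2M}(x)$ consists of non-empty subsets of $\{1,\ldots,a\}$, so at most $a-1$ of its $M=a+1$ inclusions are strict. Hence there are $j<j'$ with
$$J:=I_{2j-2}(x)=I_{2j}(x)\ \supseteq\ J':=I_{2j'-2}(x)=I_{2j'}(x).$$
By \eqref{EQ NEST}, we have $I_{2j-1}=J$ and $I_{2j'-1}=J'$ throughout $Sx$. By Lemma \ref{LEM LINE}(ii), one of $\rho_{(j,J)}$ and $\rho_{(j',J')}$ is constant on $\{k\cdot y(x) : |k|\leq\ell\}$. The two cases are alike, so suppose it is the first. Every index in $J$ is flat at $x$, so \eqref{EQ FLAT} shows that $\rho_{(j,J)}\circ y$ is constant on $Sx$. Thus, for $s\in S$ and $i=\min J$, the two points at which $c_i$ is evaluated to define $c_j^*(sx)$ and $c_j^*(x)$ have the same $\kappa_i$-color. They differ by an element of $T$, so $c_j^*(sx)=c_j^*(x)$.
\end{proof}

We can now bound the width of an admissible group. The proof passes through the group twice. Working down from the top gives some finite bound. Once that is known, every normal subgroup is codable, and we can work up from the bottom one copy of $\Z$ at a time.

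\begin{thm} \label{THM WIDTH}
If $G$ is admissible, then $w(G)\leq h(G)+1$.
\end{thm}

\begin{proof}
We first show that $w(G)<\infty$, by induction on the length $s$ of a series as in Definition \ref{DEFN ADM}. The last term $N=G_{s-1}$ has finite width by Lemma \ref{LEM ABELIAN}(ii), and it is codable by Proposition \ref{PROP CODE}. The quotient $G/N$ has a shorter series. So Proposition \ref{PROP EXT} completes the induction. By \eqref{EQ CODABLE}, it follows that every normal subgroup of an admissible group is codable.

We now prove the stated bound by induction on $h(G)$. By Lemma \ref{LEM ADM}(ii) we may assume that $G$ is finitely generated. If $G$ is finite then $w(G)=1$. Otherwise, Lemma \ref{LEM ADM}(iii) gives $N\lhd H\lhd G$ with $G/H$ finite, $H/N\cong\Z$, and $h(N)=h(G)-1$. Both $H$ and $N$ are admissible. By Proposition \ref{PROP EXT}, Proposition \ref{PROP EXTZ}, and the inductive hypothesis,
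\[
w(G)\leq w(H)\leq w(N)+1\leq h(G)+1. \qedhere
\]
\end{proof}


\section{Increasing unions} \label{SEC UNION}

In this section we pass from finite width to hyperfiniteness. In the Borel setting one could instead quote the union theorem of \cite[Theorem 1.10]{CJMST}. We give a direct argument because it is short and also yields the continuous statement. It follows the two-dimensional array construction of Gao and Jackson \cite{GJ}, which is also used in \cite[Section 9]{SS}.

Call a $G$-space $X$ \emph{separated} if for each finite $D\subseteq G$ it has a coloring $c$ with $c(gx)\neq c(x)$ whenever $g\in D$ and $gx\neq x$. By Lemma \ref{LEM PROPER}, Borel actions are separated, and so are free continuous actions on zero-dimensional Polish spaces.

For finite $R\subseteq G$, an \emph{$R$-map} is a function $\sigma:X\to X$ of the form $\sigma(x)=\gamma(x)x$, where $\gamma:X\to R$ is a coloring. A \emph{bounded map} is an $R$-map for some $R$. The composite of an $R$-map with an $R'$-map is an $RR'$-map. In a separated space the set of fixed points of each group element belongs to $\cB$. Hence so does $\{x : \sigma(gx)=\sigma(x)\}$, for every bounded map $\sigma$ and every $g$.

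\begin{lem} \label{LEM MAPS}
Let $X$ be a separated $G$-space, let $H\leq G$ have finite width $m$, let $S\subseteq H$ be finite, and let $M\geq 1$. There is a finite set $1\in R\subseteq H$ such that
\begin{enumerate}
\item[\rm (i)] some $R$-map takes at most $m$ values on each set $Sx$;
\item[\rm (ii)] there are $R$-maps $\sigma_1,\ldots,\sigma_M$ such that, for each $x$, all but at most $m-1$ of them are constant on $Sx$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $R$ large enough both for Lemma \ref{LEM MULT} and for Lemma \ref{LEM ORTHO}, applied to the group $H$, with $N=H$, $P=\{1\}$, and $F=S$ in the latter. Since $X$ is separated, it has a coloring $c$ that is injective on each set $RSx$. To an $R$-perturbation $c'$ of $c$ associate the $R$-map $\sigma(x)=gx$, where $g$ is the first element of $R$ with $c(gx)=c'(x)$. Then $\sigma$ and $c'$ take the same number of values on each set $Sx$. So the two lemmas give (i) and (ii).
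\end{proof}

The following lemma builds one row of the array. The adjustment of each map depends only on that map and on its predecessors.

\begin{lem} \label{LEM ROW}
Let $X$ be a separated $G$-space, let $H\leq G$ have finite width $m$, let $S\subseteq H$ be finite, and let $b\geq 1$. There are finite sets $R,D\subseteq H$, and a rule assigning an $R$-map $\tau[f_1,\ldots,f_i]$ to each finite sequence of bounded maps, with the following property. Suppose that at most $b$ of $f_1,\ldots,f_n$ are non-constant on any one set $Dx$. Then at most $m-1$ of the maps
$$f_i\circ\tau[f_1,\ldots,f_i],\qquad 1\leq i\leq n,$$
are non-constant on any one set $Sx$.
\end{lem}

\begin{proof}
Put $S_m=S\cup\{1\}$. For $k=m,\ldots,1$, apply Lemma \ref{LEM MAPS}(ii) to $S_k$ with $M=b$ to obtain $R_k$-maps $\sigma_{k,1},\ldots,\sigma_{k,b}$, and put $S_{k-1}=R_kS_k$. Apply it once more to obtain $R_0$-maps $\pi_1,\ldots,\pi_m$ such that for each $x$ one of them is constant on $S_0x$. Put $R=R_1\cdots R_m$ and $D=S_0R_0^{-1}$.

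Given $f_1,\ldots,f_i$ and $1\leq k\leq m$, define an $R_k$-map $\tau_{k,i}$ as follows. For $y\in X$, list in order those maps among $f_1,\ldots,f_i$ that are non-constant on $D\pi_k(y)$. If $f_i$ is the $p$-th map in this list and $p\leq b$, set $\tau_{k,i}(y)=\sigma_{k,p}(y)$. Otherwise set $\tau_{k,i}(y)=y$. Let
$$\tau[f_1,\ldots,f_i]=\tau_{1,i}\circ\cdots\circ\tau_{m,i}.$$

Fix $x$, and choose $k$ so that $\pi_k$ has a constant value $z$ on $S_0x$. Then $RSx\subseteq S_0x\subseteq Dz$. If $f_i$ is constant on $Dz$, then $f_i\circ\tau[f_1,\ldots,f_i]$ is constant on $Sx$. Each of the remaining $f_i$ has a position $p(i)\leq b$ in the list for $z$, these positions are distinct, and $\tau_{k,i}=\sigma_{k,p(i)}$ on $S_kx$. So for all but at most $m-1$ of them, $\tau_{k,i}$ is constant on $S_kx$. In that case $\tau[f_1,\ldots,f_i]$ is constant on $Sx$, because $\tau_{k+1,i}\circ\cdots\circ\tau_{m,i}$ sends $Sx$ into $S_kx$.
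\end{proof}

\begin{prop} \label{PROP UNION}
Suppose that every finitely generated subgroup of $G$ has finite width, and let $X$ be a separated $G$-space. There are bounded maps $f_1,f_2,\ldots$ such that for all $x\in X$ and $g\in G$ we have $f_n(gx)=f_n(x)$ for all but finitely many $n$.
\end{prop}

\begin{proof}
Enumerate $G$ as $g_1,g_2,\ldots$, with repetitions allowed. Put $H_k=\langle g_1,\ldots,g_k\rangle$, $m_k=w(H_k)$, and $S_1=\{1,g_1\}$. Given a finite $S_k\subseteq H_k$, apply Lemma \ref{LEM ROW} to $H_k$ and $S_k$ with $b=m_{k+1}$. Call the resulting sets $R_k$ and $D_k$ and the resulting rule $\tau_k$, and put
$$S_{k+1}=D_k\cup R_k\cdots R_1\{1,g_{k+1}\}\subseteq H_{k+1}.$$

We define bounded maps $f_{k,n}$ for $n\geq 1$ and $1\leq k\leq n+1$, thinking of $k$ as the row and $n$ as the column. The columns are built from left to right, and each column from top to bottom. Let $f_{n+1,n}$ be the identity, and for $k=n,\ldots,1$ let
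$$f_{k,n}=f_{k+1,n}\circ\tau_k[f_{k+1,k},f_{k+1,k+1},\ldots,f_{k+1,n}].$$
We claim that for $k\leq n$, at most $m_k-1$ of the maps $f_{k,k},\ldots,f_{k,n}$ are non-constant on any one set $S_kx$. Fix $n$ and use downward induction on $k$. Among $f_{k+1,k+1},\ldots,f_{k+1,n}$, at most $m_{k+1}-1$ are non-constant on $D_kx\subseteq S_{k+1}x$. (This list is empty when $k=n$.) Adding $f_{k+1,k}$ brings the count to at most $m_{k+1}$, so Lemma \ref{LEM ROW} proves the claim.

Put $f_n=f_{1,n}$. For $n\geq k$, the map $f_n$ is the composite of $f_{k,n}$ with an $R_{k-1}\cdots R_1$-map, and the latter sends both $x$ and $g_kx$ into $S_kx$. So by the claim, $f_n(g_kx)\neq f_n(x)$ for at most $m_k-1$ values of $n\geq k$.
\end{proof}


\section{Borel actions of solvable groups of finite Hirsch length} \label{SEC FINAL}

Everything is now in place for the main results. In view of Lemma \ref{LEM ADM}(i), the following theorem contains Theorems \ref{THM MAIN} and \ref{THM CONT}.

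\begin{thm} \label{THM HYP}
Let $G$ be a countable group all of whose finitely generated subgroups are admissible.
\begin{enumerate}
\item[\rm (i)] For every Borel action of $G$ on a standard Borel space $X$, the relation $E^X_G$ is hyperfinite.
\item[\rm (ii)] For every free continuous action of $G$ on a zero-dimensional Polish space $X$, the relation $E^X_G$ embeds continuously into $E_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Regard $X$ as a separated $G$-space, using the Borel sets in (i) and the clopen sets in (ii). By Theorem \ref{THM WIDTH} we may apply Proposition \ref{PROP UNION}. Define
$$x\mathrel{F_n}y\quad\Longleftrightarrow\quad f_n(x)=f_n(y).$$
If $f_n$ is an $R$-map, then $[x]_{F_n}\subseteq R^{-1}Rx$. So each $F_n$ is a finite Borel equivalence relation contained in $E^X_G$, and
$$E^X_G=\bigcup_k\bigcap_{n\geq k}F_n.$$
This proves (i). In case (ii) each $F_n$ is $G$-clopen, and Lemma \ref{LEM E0} applies.
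\end{proof}

\begin{proof}[Proof of Corollary \ref{COR LINEAR}]
If $G$ is not amenable, then it has a Borel action that is not hyperfinite \cite{JKL}. Suppose that $G$ is amenable, and let $H\leq G$ be finitely generated. By the Tits alternative \cite{T}, $H$ is virtually solvable. By the Lie--Kolchin--Mal'cev theorem \cite[15.1.4]{R}, a subgroup $H_0$ of finite index is conjugate, over the algebraic closure of $K$, to a group of upper triangular matrices. Since $H_0$ is finitely generated, the entries of these matrices lie in a finitely generated field $K_0$, and their diagonal parts form a finitely generated abelian group. The unipotent elements form a normal subgroup with a finite series whose factors embed in finite powers of the additive group of $K_0$. That additive group has finite rank, because $K_0$ either has positive characteristic or is a number field. So $h(H)<\infty$, and Theorem \ref{THM MAIN} applies.
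\end{proof}

We turn to dimension. The first part of the next theorem gives the upper bound in Theorem \ref{THM DIM}. For compact $X$, the second part says that the dynamic asymptotic dimension of Guentner, Willett, and Yu \cite{GWY} is at most $h(G)$.

\begin{thm} \label{THM UPPER}
Let $G$ be admissible and put $d=h(G)$.
\begin{enumerate}
\item[\rm (i)] Every Borel action satisfies $\asdimB(G\acts X)\leq d$.
\item[\rm (ii)] Let $G$ act freely and continuously on a zero-dimensional Polish space $X$, and let $S\subseteq G$ be finite. There are clopen sets $U_0,\ldots,U_d$ covering $X$ and a finite $K\subseteq G$ such that the endpoints of any path with steps in $S$ that stays inside one $U_j$ differ by an element of $K$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{THM WIDTH} we have $w(G)\leq d+1$. For (i), use the partition of $X$ into the fibers of the map given by Lemma \ref{LEM MAPS}(i). For (ii), assume that $1\in S$, and take $R$-maps $\sigma_0,\ldots,\sigma_d$ from Lemma \ref{LEM MAPS}(ii). Let $U_j$ be the set of $x$ such that $\sigma_j$ is constant on $Sx$. Then $\sigma_j$ is constant along every path inside $U_j$, so we may take $K=R^{-1}R$.
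\end{proof}

The lower bound involves no definability, and we do not claim it as new. For polycyclic groups it is due to Dranishnikov and Smith \cite{DS}, and the homological argument below is of a familiar kind (compare \cite{Sa} and \cite{BDGW}). We use Stammbach's theorem \cite{St} that, for a solvable group $G$, the Hirsch length is the supremum of those $k$ for which $H_k(G;V)\neq 0$ for some $\R G$-module $V$. By Shapiro's lemma this supremum does not decrease on passing to a larger group, so it is at least $h(G)$ when $G$ is virtually solvable.

\begin{prop} \label{PROP LOWER}
If the virtually solvable group $G$ has a free Borel action on a non-empty space with $\asdimB(G\acts X)\leq d<\infty$, then $h(G)\leq d$.
\end{prop}

\begin{proof}
Identify one orbit with $G$ and choose a point in each class of the relevant partition. This shows that for every finite $S\subseteq G$ there are a finite $R\subseteq G$ and a map $\pi:G\to G$ such that $\pi(x)\in Rx$ and $|\pi(Sx)|\leq d+1$ for all $x$.

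Let $C_*$ be the real oriented chain complex of the full simplex with vertex set $G$. Simplices have finite stabilizers, so $C_*$ is a projective resolution of $\R$ over $\R G$. Put $L=\ell^\infty(G)$. With the diagonal action, $C_*\otimes L$ is a projective resolution of $L$. We view its elements as functions $\psi$ from $G$ to $C_*$, so that $(g\psi)(x)=g\psi(g^{-1}x)$.

Given $\pi$ as above, define $\pi_x(v)=x\,\pi(v^{-1}x)^{-1}$. Then $\pi_x(v)\in vR^{-1}$ and $\pi_{gx}(gv)=g\pi_x(v)$. So the formula $(\Pi\psi)(x)=(\pi_x)_*\psi(x)$ defines an equivariant chain map $\Pi$ of $C_*\otimes L$ that covers the identity of $L$. It is therefore equivariantly homotopic to the identity.

Let $V$ be an $\R G$-module and let $k>d$. A class in $H_k(G;L\otimes V)$ is represented by an element of $C_k\otimes L\otimes V$ that involves only finitely many simplices. Choose $S$ to contain $v^{-1}v'$ for all vertices $v,v'$ of any one of these simplices. Then each $\pi_x$ takes at most $d+1$ values on each of them, so $\Pi\otimes\mathrm{id}_V$ annihilates the representative. Hence $H_k(G;L\otimes V)=0$. Since $G$ is amenable, the trivial module $\R$ is a direct summand of $L$, and so $H_k(G;V)=0$. It follows that $h(G)\leq d$.
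\end{proof}

Theorem \ref{THM UPPER}(i) and Proposition \ref{PROP LOWER} together prove Theorem \ref{THM DIM}.

\begin{rem}
We close with the two places where our results stop. First, by Proposition \ref{PROP LOWER}, a finitely generated solvable group of infinite Hirsch length has infinite width. For $\Z\wr\Z$ the color reduction of Lemma \ref{LEM SCALE} is still available, but the finite bound on dimension required in Section \ref{SEC UNION} is not, and we have not been able to prove hyperfiniteness. Second, we do not know whether tameness can be dropped from Definition \ref{DEFN ADM}. It is used only to supply the growth bound for Lemma \ref{LEM DESCENT} in the proof of Proposition \ref{PROP CODE}. Removing it would extend our theorems to all elementary amenable groups of finite Hirsch length, since these are (locally finite)-by-(virtually solvable) \cite[Theorem 1.9]{H}.
\end{rem}


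\end{document}
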